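\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cS}{\mathcal S}
\newcommand{\1}{\mathbf 1}
\newcommand{\emp}{\varnothing}
\newcommand{\eps}{\varepsilon}
\newcommand{\bPi}{\overline\Pi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title{On extended states and localization for mean-field random walks among random conductances}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the spectral type of random walk among random conductances (RWRC) on the Poisson Weighted Infinite Tree, the local limit of reversible Markov matrices with heavy-tailed weights. Large conductances trap the walk and create spectrum near $\pm1$. We prove that this part of the spectrum is nevertheless purely absolutely continuous. No weak disorder assumption is made: the result holds for $\alpha$-stable conductances with every $\alpha\in(0,1)$, where the walk has weakly zero speed, as well as for tempered stable conductances. In the stable case we also prove a phase transition in the bulk. On any compact subset of $(-1,1)\setminus\{0\}$, the spectrum is pure point for small $\alpha$ and purely absolutely continuous for $\alpha$ close to $1$. Thus for small $\alpha$ the model has an Anderson transition, with extended states at the spectral edges and localized states in the bulk.
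\end{abstract}

\section{Introduction}

Bordenave, Caputo and Chafa\"i \cite{BCC} placed i.i.d.\ conductances of tail index $\alpha\in(0,1)$ on the complete graph and considered the transition matrix of the resulting \emph{random walk among random conductances} (RWRC). They showed that this matrix converges locally to a random self-adjoint operator on the Poisson Weighted Infinite Tree (PWIT), whose expected spectral measure is the limiting spectral distribution. Collevecchio and Jung \cite{CJ} extended this to infinitely divisible row sums. They also found a phase transition for the walk on the tree. Under a mild condition its speed is positive if the largest conductance at a vertex has finite mean, and otherwise the speed is weakly zero. Neither paper determines the spectral type of the operator, that is, whether its states are localized or extended.

The trapping picture suggests an answer. An edge of conductance $c\gg1$ holds the walk for a time of order $c$, and carries an approximate eigenvector with eigenvalue $1-O(1/c)$. One would therefore expect localization near $\pm1$, at least when the speed is zero. Cavity computations for the trap model on sparse graphs do report localized slow modes \cite{MKS}. For L\'evy matrices, which have the same weights but no normalization, the outer part of the spectrum is known to be localized \cite{ABL}.

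We prove that the opposite is true. For a class of L\'evy measures containing both examples of \cite{CJ}, the spectrum is purely absolutely continuous in a neighborhood of $\pm1$, on both sides of the transition in the speed (Theorem \ref{thm:edge}). Localization does occur, but in the bulk. For stable conductances, every energy in $(-1,1)\setminus\{0\}$ is localized when $\alpha$ is small and extended when $\alpha$ is close to $1$ (Theorem \ref{thm:bulk}). For small $\alpha$ the two spectral types therefore coexist. To our knowledge, neither type had been established for this operator at any energy.

Extended states on trees were first constructed by Klein \cite{Kl} for the Anderson model at weak disorder; see \cite{DS,AL} for recent progress. For adjacency operators of Galton--Watson trees, absolutely continuous spectrum is present at large degree \cite{AB} and can be absent near criticality \cite{BO}, although the \emph{expected} spectral measure has an absolutely continuous part throughout the supercritical regime \cite{BCS}. Two works are closest to ours. Aizenman and Warzel \cite{AW13,AW11} showed that resonances create extended states when the sum of the Green function over spheres grows exponentially, and deduced that the spectral edges of the Anderson model with a weak bounded potential are extended. Aggarwal, Bordenave and Lopatto \cite{ABL} carried this criterion to L\'evy matrices, where it can be evaluated because the real solutions of the resolvent recursion are stable laws.

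We follow these works, and \cite{AAT}, in assuming that the recursion has a real solution and showing that it is unstable. Here, however, that solution is not explicit, and in the zero speed regime traps absorb the growth that one would like to use. Let the energy be $1-\lambda$. We use two new ingredients. The first is an exact identity showing that a real solution is negative with probability at most $\lambda^{\alpha-o(1)}$. Current is therefore nearly conserved for about $\lambda^{-\alpha}$ generations. The second is a refinement of the resonance criterion in which a path of length $n$ counts $n$ times. A trap of the right depth occurs with probability of order $\lambda^\alpha$, so resonances have total weight about
$$\lambda^{\alpha}\sum_{n\le\lambda^{-\alpha}}n\ \asymp\ \lambda^{-\alpha}.$$
This is large however small $\alpha$ may be.

Section \ref{sec:model} defines the model and its recursion. Section \ref{sec:spec} shows that the limiting spectral distribution is absolutely continuous and gives criteria for the spectral type. The main theorems are stated and proved in Section \ref{sec:type}.

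\section{The Model}\label{sec:model}

Throughout, $\Pi(dc)=k(c)\,dc/c$ is a L\'evy measure on $(0,\infty)$, where $k$ is positive, continuous and nonincreasing, and
\begin{equation}\label{A}
k(c)\asymp c^{-\alpha}\ \text{ on }(0,1],\qquad
\lim_{c\to\infty}\frac{\log k(c)}{\log c}=-\beta,
\end{equation}
for some $\alpha\in(0,1)$ and $\beta\in(0,\infty]$. We write $\bPi(s)=\Pi(s,\infty)$. Note that $\Pi[s,2s]\ge k(2s)\log2$, and that $\bPi(s)\asymp s^{-\alpha}$ on bounded sets.

\medskip
\noindent{\bf Examples:}
\begin{enumerate}
\item \emph{Stable conductances:} $k(c)=\alpha c^{-\alpha}$ and $\beta=\alpha$. This is the model of \cite{BCC}. Multiplying $k$ by a constant only rescales the conductances and does not change the walk.
\item \emph{Tempered stable conductances:} $k(c)=Cc^{-\alpha}e^{-c^p}$ with $p>0$, and $\beta=\infty$.
\end{enumerate}

The PWIT $T$ has vertex set $V=\bigcup_{g\ge0}\mathbb N^g$ and root $\emp$. Independently for each $v$, the conductances $(c_{vi})_{i\ge1}$ of the edges from $v$ to its children form a Poisson process of intensity $\Pi$. Put $c_\emp=0$ and $\rho_v=c_v+\sum_ic_{vi}$. The RWRC crosses an edge $uv$ of conductance $c$ from $u$ with probability $c/\rho_u$. Its transition operator on $\ell^2(V,\rho)$ is unitarily equivalent to the self-adjoint contraction $\cS$ on $\ell^2(V)$ with nonzero entries
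$$\cS(v,vi)=\cS(vi,v)=\frac{c_{vi}}{\sqrt{\rho_v\rho_{vi}}}.$$
Let $\mu$ be the spectral measure of $\cS$ at $\delta_\emp$. It is symmetric, since $T$ is bipartite.

Define $\cS_n$ in the same way on the complete graph with $n$ vertices, with i.i.d.\ conductances whose row sums converge to the driftless infinitely divisible law with L\'evy measure $\Pi$. By \cite[Section 3]{CJ}, or \cite{BCC} in the stable case, the spectral measure of $\cS_n$ at a fixed vertex converges in law to $\mu$, and the empirical spectral distribution converges to $\E\mu$.

\subsection{The recursion on the PWIT}

Let $T_v$ be the weighted tree formed by $v$ and its descendants. The pairs $(c_i,T_i)_{i\ge1}$ form a Poisson process. We often use the Mecke formula \cite[Theorem 4.1]{LP}: if $T^{(i)}$ is $T$ with the $i$th branch removed and $T',T''$ are independent copies of $T$, then
$$\E\sum_iF(c_i,T_i,T^{(i)})=\int\Pi(dc)\,\E F(c,T',T'').$$

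Write $z=E+i\eta$ and set
\begin{equation}\label{phi}
w=w_z(c,x)=\frac{c}{zc+x},\qquad
\phi=\phi_z(c,x)=c(z-w)=w\,\big(zx+(z^2-1)c\big).
\end{equation}
Direct computation gives
\begin{equation}\label{im}
\Im\phi=|w|^2\Im x+\eta c(1+|w|^2),\qquad \partial_c\phi=z-2w+zw^2 .
\end{equation}
For $\eta>0$, let $\cS^v$ be the compression of $\cS$ to $\ell^2(T_v)$, and define $h_v(z)$ by
$\langle\delta_v,(z-\cS^v)^{-1}\delta_v\rangle=\rho_v/(zc_v+h_v(z))$. The Schur complement formula gives
\begin{equation}\label{rec}
h_v(z)=\sum_i\phi_z\big(c_{vi},h_{vi}(z)\big),\qquad
\int\frac{\mu(ds)}{z-s}=\frac{\rho_\emp}{h_\emp(z)} .
\end{equation}
The function $h_v$ depends only on $T_v$. We abbreviate $h=h_\emp$ and $\phi_i=\phi_z(c_i,h_i)$. Both are Herglotz functions of $z$, and $\Im h\ge\eta\rho_\emp$.

Below, $a$ and $C$ are positive constants that may change from line to line, and $\delta\in(0,\frac12]$.

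\begin{lem}\label{lem:edge}
Let $\delta\le E\le1$, $0\le\eta\le1$, $x\in\C$ and $u=|\Re x|/E$. There is $C$, depending only on $\delta$, such that $|\phi|\le Cc$ for $c\notin[u/2,2u]$, and for all $s>0$
$$\int_{u/2}^{2u}\min(1,|\phi|/s)\,\Pi(dc)\le C\,k(u/2)\min\Big\{1,\frac us\log\Big(2+\frac su\Big)\Big\}.$$
\end{lem}

\begin{proof}
We have $|zc+x|\ge E|c-u|$, so $|\phi|\le2c+c^2/(E|c-u|)$. On $[u/2,2u]$ this is at most $Cu^2/|c-u|$, and the density of $\Pi$ is at most $2k(u/2)/u$.
\end{proof}

By \eqref{A} it follows that, uniformly in such $z$ and $x$, and for $r\le1$,
\begin{equation}\label{unif}
\int\min(1,|\phi|)\,d\Pi\le C,\qquad
\int_0^r\min(1,|\phi|)\,d\Pi\le Cr^{1-\alpha}\log\frac2r .
\end{equation}
Likewise $\int\min(1,|\phi|/s)\,d\Pi\to0$ uniformly as $s\to\infty$. Hence $\sum_i|\phi_i|$ is tight, uniformly in $z$.

\begin{lem}\label{lem:fourier}
There are $a,A,\eta_0>0$, depending only on $\delta$, such that for $\delta\le E\le1-\delta$, $0<\eta\le\eta_0$ and $t>0$,
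$$\max\big\{|\E e^{ith(z)}|,\ |\E e^{it\Re h(z)}|\big\}\le\exp\big(-a\bPi(A/t)\big).$$
\end{lem}

\begin{proof}
Fix $x$. By \eqref{im}, $\partial_c\phi$ is close to $z$ when $c/|x|$ is small and close to $z-1/z$ when $c/|x|$ is large. So for small $\eta_0$ there is $B=B(\delta)$ such that, on each of the ranges $c\le|x|/B$ and $c\ge B|x|$, the derivative $\partial_c\Re\phi$ has constant sign and modulus in $[1/B,B]$.

If $[s,2s]$ lies in one of these ranges and $st\ge4\pi B$, then $\cos(t\Re\phi)\le0$ on a fixed proportion of $[s,2s]$, hence on a set of $\Pi$-measure at least $a\,k(2s)$. This applies to all but boundedly many of the values $s=2^j\cdot4\pi B/t$, $j\ge0$. As $k$ is nonincreasing, summing gives
$$\Pi\{c:\cos(t\Re\phi)\le0\}\ge a\bPi(A/t).$$
Now use $|\E e^{ith}|=\exp\big(-\E\int(1-e^{-t\Im\phi}\cos(t\Re\phi))\,d\Pi\big)$, where $x$ is distributed as $h$, and the same formula for $\Re h$.
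\end{proof}

The bound is integrable in $t$. So for these $z$ the variable $\Re h(z)$ has a density bounded uniformly in $\eta$. Since $i/y=\int_0^\infty e^{ity}dt$ when $\Im y>0$, we also get
\begin{equation}\label{wegner}
\big|\E\,(h(z)+\zeta)^{-1}\big|\le C\qquad\text{whenever }\Im\zeta\ge0 .
\end{equation}

\section{The limiting spectrum}\label{sec:spec}

\begin{thm}[Regularity of the limiting spectral distribution]\label{thm:lsd}
The measure $\E\mu$ is absolutely continuous and has support $[-1,1]$. Almost surely, the spectrum of $\cS$ is $[-1,1]$.
\end{thm}

\begin{proof}
Put $\sigma=\mu/\rho_\emp$. By \eqref{rec} and \eqref{wegner}, $\E\sigma$ has a locally bounded density on $(0,1)$. So $\E\mu$ is absolutely continuous there, and it remains to exclude atoms at $1$ and $0$.

An eigenfunction of the walk in $\ell^2(V,\rho)$ with eigenvalue $1$ has zero Dirichlet energy. It is then constant, which is impossible since $\sum_v\rho_v=\infty$. Next, $h(i\eta)=iy(\eta)$ with $y>0$, and $\mu(\{0\})=\lim_{\eta\to0}\eta\rho_\emp/y(\eta)$. If this were positive with positive probability, then almost surely some child would have $y_i(\eta)=O(\eta)$. By \eqref{rec}, $y\ge c_i^2/(\eta c_i+y_i)\to\infty$ almost surely, a contradiction.

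Finally, let $0<s<1$. On a path with conductances $s,1-s,s$, the walk has the eigenfunction $(1,s,-s,-1)$ with eigenvalue $s$. With positive probability the root starts a path whose conductances are within $\eps$ of these values, while all other conductances at its four vertices sum to less than $\eps$. This gives a unit vector $\psi$ with $\|(\cS-s)\psi\|\le C\sqrt\eps$ and $\psi(\emp)\ge a$, so $s$ is in the support of $\E\mu$. Almost surely such a path starts at one of the infinitely many children with $c_i<\eps$. This proves the last claim.
\end{proof}

For almost every $E\in(0,1)$, the limit $h(E)=\lim_{\eta\downarrow0}h(E+i\eta)$ exists and is finite almost surely. At such $E$ the recursion in \eqref{rec} remains valid. Indeed, the terms with $c_i\ge r$ converge almost surely, and the sum of the others is small in probability, uniformly in $\eta$, by \eqref{unif}. If $\Im h(E)>0$ with positive probability, then almost surely this holds at some child, and hence at the root by \eqref{im}. Otherwise $h(E)\in\R$ almost surely, and we call $E$ a \emph{real energy}.

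The second part of the next result is a version of the Simon--Wolff criterion \cite{SW}.

\begin{prop}[Criteria for the spectral type]\label{prop:type}
Let $I\subset(0,1)$ be an open interval.
\begin{enumerate}
\item[(i)] If $I$ contains no real energy, then almost surely $\cS$ has purely absolutely continuous spectrum in $\pm I$, and the density of $\mu$ is positive almost everywhere there.
\item[(ii)] If for each $E\in I$ we have $D(E):=\lim_{\eta\downarrow0}\eta^{-1}\Im h(E+i\eta)<\infty$ almost surely, then almost surely $\cS$ has pure point spectrum in $\pm I$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $I\subset[\delta,1-\delta]$. It suffices to treat $\mu$. Indeed, the Mecke formula is symmetric in the two ends of an edge, so an almost sure property of the tree seen from the root holds at all children, and by induction at every vertex.

Apply the Mecke formula, and then \eqref{wegner} with $\zeta$ equal to the term of the distinguished child. For measurable $f\ge0$ this gives
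\begin{equation}\label{avg}
\E\int_I\sum_if(c_i,T_i,E)\,\sigma(dE)\le C\int_IdE\int\Pi(dc)\,\E f(c,T,E).
\end{equation}

(i) Let $f$ be the indicator that $h(E+i0)$ fails to exist in the open upper half-plane. The right side of \eqref{avg} vanishes. So almost surely, for $\mu$-almost every $E\in I$, we have $\liminf_{\eta\downarrow0}\Im h(E+i\eta)\ge\Im\phi_1(E+i0)>0$. The singular part of $\mu$ is carried by the set where $h(E+i\eta)\to0$, and hence vanishes on $I$. The density $\rho_\emp\Im h/(\pi|h|^2)$ is positive almost everywhere by Fubini's theorem.

(ii) The ratio $\eta^{-1}\Im\phi_i$ increases to a limit $D_i(E)$ as $\eta\downarrow0$, and $D=\sum_iD_i$. This Poisson sum is almost surely finite, so $\E\sum_i\min(1,D_i(E))<\infty$ for each $E\in I$. Apply \eqref{avg} to $\1\{D_i=\infty\}$, and to $\min(1,D_i)$ on the sets of energies where the last expectation is bounded. It follows that almost surely $D(E)<\infty$ for $\mu$-almost every $E\in I$.

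At such $E$, the Herglotz representation gives $h(E+i\eta)=h(E)+i\eta D(E)+o(\eta)$ with $h(E)$ real. The set where $h(E)\ne0$ carries neither singular nor absolutely continuous mass. If $h(E)=0$, then $\mu(\{E\})=\rho_\emp/D(E)>0$.
\end{proof}

\section{Spectral type of the RWRC}\label{sec:type}

\begin{thm}[Extended states at the spectral edges]\label{thm:edge}
Assume \eqref{A}. There is $\lambda_0=\lambda_0(\Pi)>0$ such that, almost surely, the spectrum of $\cS$ is purely absolutely continuous on
$$[-1,-1+\lambda_0]\cup[1-\lambda_0,1],$$
and the density of $\mu$ is positive almost everywhere on this set.
\end{thm}

\begin{thm}[Phase transition in the bulk]\label{thm:bulk}
Let the conductances be $\alpha$-stable, and fix $\delta\in(0,\frac12)$. There are $0<\alpha_0<\alpha_1<1$, depending on $\delta$, such that almost surely the spectrum of $\cS$ in $\{\delta\le|E|\le1-\delta\}$ is
\begin{enumerate}
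\item[(i)] pure point, with a dense set of eigenvalues, if $\alpha\le\alpha_0$;
\item[(ii)] purely absolutely continuous, if $\alpha\ge\alpha_1$.
\end{enumerate}
\end{thm}

Both phases are visible in the finite matrices. Let $(\psi_j)$ be a real orthonormal eigenbasis of $\cS_n$ with eigenvalues $(E_j)$, and put
$$Q_n(I,\eps)=\frac1n\sum_{v=1}^n\ \sum_{j,l:\ E_j,E_l\in I,\ |E_j-E_l|\le\eps}\psi_j(v)^2\psi_l(v)^2 .$$

\begin{cor}[Eigenvectors on the complete graph]\label{cor}
Let $I$ be a closed interval of positive length. If $I$ lies in the region of Theorem \ref{thm:edge} or Theorem \ref{thm:bulk}(ii), then $\lim_{\eps\to0}\limsup_n\E Q_n(I,\eps)=0$, and in particular
$$\frac1n\sum_{j:\,E_j\in I}\|\psi_j\|_4^4\longrightarrow0\quad\text{in probability.}$$
If $I$ lies in the region of Theorem \ref{thm:bulk}(i), then $\lim_{\eps\to0}\liminf_n\E Q_n(I,\eps)>0$.
\end{cor}

\noindent{\bf Remarks:}
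\begin{enumerate}
\item By \cite{CJ}, the speed is positive if $\beta>1$ and weakly zero if $\beta<1$. Theorem \ref{thm:edge} shows that this transition does not change the spectral type of the slow modes.
\item For stable conductances with $\alpha\le\alpha_0$, the spectrum is pure point on $[\delta,1-\delta]$ and purely absolutely continuous on $[1-\lambda_0,1]$. We do not prove that a single mobility edge separates these intervals, and we do not treat a neighborhood of $0$.
\item The last statement of Corollary \ref{cor} is localization in an averaged sense, in the spirit of \cite{ABL}. It does not control individual eigenvectors.
\end{enumerate}

\subsection{Real energies and resonances}

Fix a real energy $E=1-\lambda\in[\delta,1)$, and write $w=w_E$ and $\phi=\phi_E$. Let $\nu$ be the law of $h=h(E)$. It has a bounded density by Lemma \ref{lem:fourier}. The terms $\phi_i$, which we call \emph{jumps}, form a Poisson process whose intensity $\Lambda$ is the image of $\Pi\otimes\nu$ under $\phi$. By \eqref{phi},
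\begin{equation}\label{q}
q:=\Lambda(-\infty,0)=\E\Big[\bPi\Big(\frac{Eh}{1-E^2}\Big);h>0\Big]+\E\Big[\bPi\Big(\frac{|h|}E\Big);h<0\Big]<\infty .
\end{equation}
Let $\nu_+$ be the law of the sum of the positive jumps. Its support is unbounded, since $\phi(c,x)>0$ for $c$ small compared with $|x|$. Split $\nu$ according to whether there is a negative jump:
$$\nu=\nu^\circ+\nu^\bullet,\qquad \nu^\circ=e^{-q}\nu_+,\qquad \nu^\bullet\ge\nu^\circ*\Lambda|_{(-\infty,0)} .$$

As in \cite{BCS}, we regard one step of the real recursion as an element of $SL_2(\R)$. Here it is
\begin{equation}\label{g}
g_{c,Y}=\frac1c\begin{pmatrix}Y+Ec&c\,(EY-(1-E^2)c)\\1&Ec\end{pmatrix},\qquad
g_{c,Y}\binom x1=\frac1{w(c,x)}\binom{Y+\phi(c,x)}1 .
\end{equation}
Let $M$, $M^\circ$, $M^\bullet$ be the images of $\Pi\otimes\nu$, $\Pi\otimes\nu^\circ$, $\Pi\otimes\nu^\bullet$ under $(c,Y)\mapsto g_{c,Y}$. A subscript $K$ denotes restriction to $c\in[1/K,K]$ and $|Y|\le K$. Powers of these measures are convolution powers.

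Let $\xi$ denote a unit vector of $\R^2$ up to sign. We identify $x\in\R\cup\{\infty\}$ with the direction of $(x,1)$. Write $g\cdot\xi=g\xi/\|g\xi\|$, and let $d\xi$ be the uniform probability measure. For a suitable angular coordinate $\omega$ we have
\begin{equation}\label{svd}
\|g\xi\|^2=\|g\|^2\cos^2\omega+\|g\|^{-2}\sin^2\omega .
\end{equation}
Integrating gives the familiar estimate for the Harish-Chandra function,
\begin{equation}\label{Xi}
\Xi(g):=\int\frac{d\xi}{\|g\xi\|}\asymp\frac{1+\log\|g\|}{\|g\|}.
\end{equation}
The logarithm is the source of the factor $n$ mentioned in the introduction.

\begin{lem}[One trap randomizes the direction]\label{lem:mix}
Let $L=40/\delta$ and choose $R$ with $\nu^\circ[2L+1,R]\ge1/R$. There are $a,A,K_0>0$, depending only on $\Pi,\delta,R$, such that $N=M^\circ_{K_0}*M^\bullet_{K_0}$ satisfies
$$\int f(g\cdot\xi_0)\,N(dg)\ge a\,k(A/\lambda)\int f(\xi)\,d\xi\qquad\text{for all $\xi_0$ and all }f\ge0 .$$
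\end{lem}

\begin{proof}
Let $x\in[1,R]$. The function $c\mapsto\phi(c,x)$ is concave, and decreases from $0$ to $-\infty$ on $c\ge Ex/(1-E^2)$. There $E\le w\le1/E$. By \eqref{phi}, it takes the values in $[-2R,0)$ at points $c\le A/\lambda$. By \eqref{im}, $0>\partial_c\phi=(1-w)^2-\lambda(1+w^2)\ge-C\lambda$. Thus $\Lambda$ has density at least $a\,k(A/\lambda)$ on $[-2R,0)$. Convolving with $\nu^\circ$, we see that $\nu^\bullet$ has density at least $a\,k(A/\lambda)$ on $[-2L,2L]$.

Now take any $x\in\R\cup\{\infty\}$. On one of the intervals $c\in[1,2]$, $c\in[4,5]$ we have $|Ec+x|\ge E$, and so $|\phi(c,x)|\le L$. Hence the step $M^\bullet_{K_0}$ sends $x$ to a measure with density at least $a\,k(A/\lambda)$ on $[-L,L]$.

For the second step take $c\in[1,2]$ and $Y\in[0,R]$. The map $x\mapsto Y+Ec-c^2/(Ec+x)$ has bounded distortion with respect to $d\xi$. The image of $[-L,L]$ misses only points within $4/(L-2)\le\delta/8$ of $Y+Ec$. So for each $Y$, every point of $\R\cup\{\infty\}$ is covered for a set of $c$ of length at least $3/4$. Integrating in $c$ and $Y$ finishes the proof.
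\end{proof}

The next lemma expresses the stability of a real solution. The idea of comparing $\Im h$ with its own quantile comes from \cite{AW13}.

\begin{lem}\label{lem:stab}
For all $n,K\ge1$ we have $\inf_\xi M_K^n\{g:\|g\xi\|<1\}\le1$.
\end{lem}

\begin{proof}
Suppose that the infimum is $m>1$. Put $y_v(\eta)=\Im h_v(z)/(1+|h_v(z)|^2)$, and let $W_v(z)$ be the product of the factors $w_z(c_u,h_u(z))$ over the vertices $u\neq\emp$ on the path to $v$. By \eqref{im},
$$y_\emp(\eta)\ge J_v(\eta)\,y_v(\eta),\qquad J_v(\eta):=|W_v(z)|^2\,\frac{1+|h_v(z)|^2}{1+|h_\emp(z)|^2}.$$
By \eqref{g}, $J_v(\eta)\to J_v=\|g_v\xi_v\|^{-2}$ almost surely as $\eta\to0$. Here $\xi_v$ is the direction of $(h_v(E),1)$, and $g_v$ is the product of the matrices $g_{c,Y}$ along the path, $Y$ being the sum of the jumps from the side branches.

Fix $\eps\in(0,1)$, and choose $t_\eta>0$ with $\PP(y_\emp>t_\eta)\le\eps\le\PP(y_\emp\ge t_\eta)$. Using $T_v$ and an independent coin at $v$, define an event $\mathcal B_v$ of probability exactly $\eps$ on which $y_v(\eta)\ge t_\eta$. Let $\mathcal V$ be the set of vertices in generation $n$ whose path to the root has all conductances in $[1/K,K]$. Then $\E|\mathcal V|^2<\infty$.

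Let $Z$ count the $v\in\mathcal V$ for which $J_v>1$ and $\mathcal B_v$ holds. Applying the Mecke formula $n$ times gives $\E Z\ge m\eps$. Given the conductances in the first $n$ generations, the events $\mathcal B_v$, $v\in\mathcal V$, are independent. So $\E Z(Z-1)\le\eps^2\E|\mathcal V|^2$.

With probability tending to one as $\eta\to0$, every $v\in\mathcal V$ with $J_v>1$ has $J_v(\eta)>1$. In that case $Z\ge1$ implies $y_\emp>t_\eta$. Since $\PP(Z\ge1)\ge\E Z-\E Z(Z-1)$, letting $\eta\to0$ gives
$$\eps\ge m\eps-\eps^2\,\E|\mathcal V|^2 .$$
This is false for small $\eps$.
\end{proof}

\begin{prop}[Resonance bounds at a real energy]\label{prop:res}
For each $K$,
\begin{equation}\label{res1}
\int\Xi\,dM_K^n=O(n)\qquad\text{as }n\to\infty .
\end{equation}
Moreover, with $R$ and $A$ as in Lemma \ref{lem:mix}, and $C$ depending only on $\Pi,\delta,R$,
\begin{equation}\label{res2}
k(A/\lambda)\sum_{n\ge0}\int\Xi\,d(M^\circ)^n\le C .
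\end{equation}
\end{prop}

\begin{proof}
We may take $K$ large. Let $B=B(K_0)$ bound the norms on the support of $N$. If $\|g\|\ge2B$, then $\{\xi:\|g\xi\|<1/B\}$ has measure at least $a/\|g\|$ by \eqref{svd}. Since $M_K^{n+2}\ge M_K^n*N$, Lemmas \ref{lem:mix} and \ref{lem:stab} show that
$$\sup_n\int_{\|g\|\ge2B}\|g\|^{-1}M_K^n(dg)<\infty .$$
As $\|g_{c,Y}\|\ge1/c$, the matrices $g_0$ with $\|g_0\|\ge4B^2$ have positive $M_K$-measure. If $\|g\|<2B$, then $2B\le\|gg_0\|\le C_K$. So the last display at $n+1$ also bounds $M_K^n\{\|g\|<2B\}$. Thus $\int\|g\|^{-1}dM_K^n$ is bounded in $n$. Since $\log\|g\|\le C_Kn$ on the support of $M_K^n$, \eqref{res1} follows from \eqref{Xi}.

Next, Lemma \ref{lem:mix} gives, for every $\xi$,
$$\int\|g\xi\|^{-1}\,\big((M_K^\circ)^n*N\big)(dg)\ \ge\ a_n:=\frac{a\,k(A/\lambda)}B\int\Xi\,d(M_K^\circ)^n .$$
Expand $M_K^m=(M_K^\circ+M_K^\bullet)^m$ into words in the letters $\circ$ and $\bullet$. Distinct sequences of blocks $\circ^{n+1}\bullet$ give distinct words. Using $\|gg'\xi\|=\|g(g'\cdot\xi)\|\,\|g'\xi\|$, we obtain for $0<s<1$
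$$\sum_{j\ge0}\Big(\sum_{n\ge0}a_ns^{n+2}\Big)^j\le\sum_{m\ge0}s^m\int\Xi\,dM_K^m .$$
The right side is finite by \eqref{res1}. Hence $\sum_na_n\le1$, and letting $K\to\infty$ proves \eqref{res2}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:edge}}

By Proposition \ref{prop:type}(i) and Theorem \ref{thm:lsd}, it suffices to show that there is no real energy close to $1$. Suppose that $E=1-\lambda$ is real, with $\lambda\le1/10$ sufficiently small, and take $\delta=1/2$. We will contradict \eqref{res2}. All constants in this subsection are independent of $\lambda$.

\begin{lem}\label{lem:apriori}
The density of $\nu_+$ is at most $C$, and $\int x^{-j}\nu_+(dx)\le C_j$ for all $j>0$. For every $r>0$ there is $R$ such that $\nu[r,R]\ge1/R$ and $\nu_+[r,R]\ge1/R$.
\end{lem}

\begin{proof}
If $c\le|x|/4$, then $|w|\le1/3$ and $c/2\le\phi\le2c$. Let $m>0$ be a median of $|h|$. Then
\begin{equation}\label{small}
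\Lambda[s/2,4s]\ge\tfrac12\Pi[s,2s]\ge as^{-\alpha}\qquad\text{for }s\le\min(m,1)/8 .
\end{equation}
Suppose that $m\le1$. The number of jumps in $[m/16,m/2]$ is Poisson with mean at least $am^{-\alpha}$. Given the other jumps, and an i.i.d.\ sequence from which these jumps are drawn, at most $33$ values of that number are compatible with $|h|\le m$. So $1/2\le Cm^{\alpha/2}$. Thus $m$ is bounded below, and \eqref{small} holds for all $s\le s_0$, with $s_0$ independent of $\lambda$.

Taking $s=1/|t|$ gives $|\widehat{\nu_+}(t)|\le e^{-a|t|^\alpha}$ for $|t|\ge1/s_0$, which bounds the density. Also $\nu_+[0,s/2)\le\exp(-as^{-\alpha})$ for $s\le s_0$, which bounds the negative moments.

Finally, the number of jumps in $[s_0/2,4s_0]$ is Poisson with mean in $[a,C]$, by \eqref{small} and \eqref{unif}. It is independent of the other jumps, whose moduli have a tight sum. Prescribing a large fixed value for this number proves the last claim.
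\end{proof}

The following identity is a relative of Foster's theorem on effective resistances. Let $\tau=-dk$, a positive measure with $\tau(c,\infty)=k(c)$.

\begin{lem}\label{lem:index}
Let $x,y$ be independent with law $\nu$, and let $\ind(c)$ be the number of negative eigenvalues of
$\left(\begin{smallmatrix}Ec+x&-c\\-c&Ec+y\end{smallmatrix}\right)$. Then
$$\E\int\big(\ind(c)-\ind(0)\big)\,\tau(dc)=0,$$
and the integral converges absolutely.
\end{lem}

\begin{proof}
First let $\eta>0$, and let $x,y$ be independent copies of $h(z)$. Put
$$\Delta(c)=(zc+x)\big(y+\phi_z(c,x)\big)=xy+zc(x+y)+(z^2-1)c^2 .$$
We have $\sum_i|\phi_i|\le C\rho_\emp/\eta$ and $|h|\ge\eta\rho_\emp$. So we may apply the Mecke formula to $1=\sum_i\phi_i/h$. Symmetrizing in $x,y$ and then using Fubini's theorem, we get
$$1=\E\int\frac{c\,(zx+(z^2-1)c)}{\Delta(c)}\,\Pi(dc)
=\frac12\E\int_0^\infty k(c)\frac{\Delta'(c)}{\Delta(c)}\,dc
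=\frac12\E\int\log\frac{\Delta(c)}{\Delta(0)}\,\tau(dc).$$
The logarithm is continuous in $c$ and vanishes at $0$. Its imaginary part is
$$\vartheta(c)=\arg(zc+x)+\arg\big(y+\phi_z(c,x)\big)-\arg x-\arg y,$$
with all arguments in $(0,\pi)$. Hence $\E\int\vartheta\,d\tau=0$.

As $\eta\to0$, $\vartheta(c)\to\pi(\ind(c)-\ind(0))$ almost everywhere for $\tau\otimes\PP$, because $Ec+x$ and $y+\phi(c,x)$ are the pivots of the matrix. Moreover $|\vartheta(c)|\le C\min(1,c/|x|+c/|y|)$, by the formula for $\Delta$. The $\tau$-integral of this bound is at most $C(1+|x|^{-\alpha}+|y|^{-\alpha})$. This is uniformly integrable as $\eta\to0$, since $\Re h(z)$ has a density bounded uniformly in $\eta$. So we may pass to the limit.
\end{proof}

\begin{prop}[Negative values are rare]\label{prop:rare}
For every $0<b<\beta$ we have $q\le C\lambda^b$, and $\nu(t,\infty)\le C(e^{-at}+\lambda^b)$ for all $t>0$.
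\end{prop}

\begin{proof}
Put $U=\E[\bPi(h/(8\lambda));h>0]$, and fix $r$ with $\bPi(r)\le1/2$. We examine the signs in Lemma \ref{lem:index}. The determinant of the matrix is $\Delta(c)=xy+Ec(x+y)-(1-E^2)c^2$.

If $x,y>0$, then $\ind(0)=0$ and $\ind(c)\le\1\{c>x/(4\lambda)\}$. These pairs contribute at most $\E[k(h/(4\lambda));h>0]\le CU$.

For all other pairs $\ind(c)\le\ind(0)$, because a positive diagonal entry forces $\ind(c)\le1$. Suppose in particular that $x=-u\in[-r,0)$, $y\ge4r$ and $2u\le c\le r/(8\lambda)$. Then
$$\Delta(c)\ge cy\Big(-\frac12+\frac34E-\frac1{16}\Big)>0,$$
so $\ind(c)-\ind(0)=-1$. For small $\lambda$, this range of $c$ has $\tau$-measure at least $k(2u)/2\ge a\bPi(u)$. Also $\PP(y\ge4r)\ge a$ by Lemma \ref{lem:apriori}. Lemma \ref{lem:index} therefore gives
$$\E\big[\bPi(|h|);-r\le h<0\big]\le CU .$$
Since $\PP(h<0)\le q$, we have $\E[\bPi(|h|);h<-r]\le q/2$. So \eqref{q} yields $q\le CU+q/2$, that is, $q\le CU$.

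We now bound $U$. By \eqref{A}, $\bPi(s)\le C(s^{-b}+s^{-\max(b,\alpha)})$ for all $s>0$. The negative moments in Lemma \ref{lem:apriori} then give
\begin{equation}\label{deep}
\int\Big(1+\frac1x\Big)\bPi\Big(\frac x{8\lambda}\Big)\nu_+(dx)\le C\lambda^b .
\end{equation}
The measure $\nu^\bullet$ is the convolution of $\nu_+$ with a measure of mass at most $q$, so its density is at most $Cq$. Its contribution to $U$ is at most
$$Cq\int_0^1\bPi\Big(\frac x{8\lambda}\Big)dx+q\,\bPi\Big(\frac1{8\lambda}\Big)=o(1)\,q\qquad\text{as }\lambda\to0 .$$
Thus $q\le C\lambda^b+o(1)q$, which proves the first claim.

For $x>0$ we have $\phi(c,x)\le\min(c,x)$. Hence
$$(h_v)_+\le\sum_{i:\,c_{vi}>r}(h_{vi})_++Z_v+Z_v',$$
where $Z_v=\sum_{i:\,c_{vi}\le r}c_{vi}$ and $Z_v'=\sum_{i:\,h_{vi}<0}|\phi(c_{vi},h_{vi})|$. Let $\mathcal C$ be the cluster of the root formed by the edges with conductance above $r$. It is a Poisson Galton--Watson tree with mean offspring at most $1/2$. Iterating, we get $h\le\sum_{v\in\mathcal C}(Z_v+Z_v')$.

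Given $\mathcal C$, the $Z_v$ are i.i.d. Both $Z_v$ and $|\mathcal C|$ have an exponential moment, so $\sum_{\mathcal C}Z_v$ has an exponential tail. Finally, by \eqref{unif},
$$\PP\Big(\sum_{v\in\mathcal C}Z'_v\ge1\Big)\le\E|\mathcal C|\ \E\min(1,Z'_\emp)\le C\,\PP(h<0)\le Cq .$$
This proves the second claim.
\end{proof}

Let $M_+$ be the restriction of $M^\circ$ to $c\le Y/(4\lambda)$. By \eqref{g}, it is carried by matrices with nonnegative entries. Put $t=\log^2(1/\lambda)$, and for a nonzero row vector $p=(p_1,p_2)$ with $p_1,p_2\ge0$ define
$$\Phi(p)=\int_0^t\frac{x}{p_1x+p_2}\,\nu^\circ(dx).$$
Proposition \ref{prop:rare} gives $\int_0^tx\,\nu(dx)\le C$ and $e^{-q}\ge1/2$. Together with Lemma \ref{lem:apriori}, this shows that
\begin{equation}\label{Phi}
\Phi(p)\asymp\frac1{p_1+p_2}.
\end{equation}

\begin{prop}[Current is almost conserved]\label{prop:flow}
For every $0<b<\beta$ there is $C$ such that, for all such $p$,
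$$\int\Phi(pg)\,M_+(dg)\ge\theta\,\Phi(p),\qquad\text{where }\theta=\frac{1-C\lambda^b}{1-\lambda}.$$
\end{prop}

\begin{proof}
Write $\phi_+=\max(\phi(c,x),0)$. The Mecke formula for the positive jumps gives
$$\Phi(p)=\int\nu^\circ(dY)\int\Pi(dc)\int\nu(dx)\ \frac{\phi_+\,\1\{Y+\phi_+\le t\}}{p_1(Y+\phi_+)+p_2}.$$
Consider first the part in which $x$ is drawn from $\nu^\circ$, $x\le t$ and $c\le Y/(4\lambda)$. There $\phi_+\le Ewx$ by \eqref{phi}. By \eqref{g}, the integrand is at most $Ex/\big(p\,g_{c,Y}\binom x1\big)$. So this part is at most $(1-\lambda)\int\Phi(pg)M_+(dg)$.

Everywhere, the integrand is at most $\min(\phi_+,t)(1+1/Y)/(p_1+p_2)$. By \eqref{unif}, $\int\min(\phi_+,t)\,d\Pi\le Ct$ for every $x$. Using \eqref{deep} for the range $c>Y/(4\lambda)$, we see that the remaining parts total at most
$$\frac{Ct\,\big(q+\nu(t,\infty)+\lambda^b\big)}{p_1+p_2}\le Ct\lambda^b\,\Phi(p).$$
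Since $b<\beta$ is arbitrary, the factor $t$ can be absorbed.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:edge}.}
Let $M_1$ be the restriction of $M_+$ to $c\in[1,2]$ and $Y\in[1,R]$. By Lemma \ref{lem:apriori} we can fix $R$ so that $M_1$ has mass at least $a$. Its matrices are bounded, so \eqref{Phi} gives $\int\Phi(pg)M_1(dg)\ge a\Phi(p)$.

On nonnegative matrices of determinant one, the product $g_{11}g_{22}$ of the diagonal entries is supermultiplicative and at least $1$. On the support of $M_1$ it equals $E(Y+Ec)/c\ge5/4$. So if $j$ of the nonnegative factors in $g=g_1\cdots g_n$ come from $M_1$, then $\|g\|^2\ge(5/4)^j$. With $p=(1,1)$, \eqref{Xi} and \eqref{Phi} give $\Xi(g)\ge aj\,\Phi(pg)$. Integrating the factors from right to left and using Proposition \ref{prop:flow}, we obtain
$$\int\Xi\,dM_+^n\ \ge\ a\sum_{l=0}^{n-1}\int\Phi(pg)\,\big(M_+^l*M_1*M_+^{n-1-l}\big)(dg)\ \ge\ a\,n\,\theta^{n-1}.$$
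By Lemma \ref{lem:apriori} and the bound $e^{-q}\ge1/2$, the constants in \eqref{res2} do not depend on $\lambda$. Since $M_+\le M^\circ$, we conclude that
\begin{equation}\label{final}
k(A/\lambda)\sum_{n\ge1}n\,\theta^{n-1}\le C .
\end{equation}

If $\beta>1$, choose $b\in(1,\beta)$. Then $\theta>1$ for small $\lambda$, and the series diverges. If $\beta\le1$, choose $b\in(\beta/2,\beta)$. Then $\theta\ge1-C\lambda^b$, and by \eqref{A} the left side of \eqref{final} is at least $\lambda^{\beta-2b+o(1)}$, which tends to infinity as $\lambda\to0$. In both cases \eqref{final} fails for small $\lambda$. So there is no real energy near $1$. \qed

\subsection{Proof of Theorem \ref{thm:bulk}}

For part (i) we use a fractional moment argument in the spirit of \cite{AM}. Take $k(c)=\alpha c^{-\alpha}$ with $\alpha\le1/100$, and put $\gamma=1/20$. Let $\delta\le E\le1-\delta$, $0<\eta\le\eta_0$ and $h=h(z)$. Unless indicated otherwise, constants in this subsection depend only on $\delta$.

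\begin{lem}\label{lem:frac}
For every $\zeta\in\C\setminus\{0\}$ we have $\E|h+\zeta|^{-\gamma}\le C|\zeta|^{-\gamma}\min(1,|\zeta|^{2\alpha})$.
\end{lem}

\begin{proof}
Esseen's inequality \cite[Lemma 1.16]{Pe} bounds the probability that a real variable $X$ lies in a given interval of length $2s$ by $Cs\int_0^{1/s}|\E e^{itX}|\,dt$. With Lemma \ref{lem:fourier} it gives
\begin{equation}\label{coarse}
\PP(|h+\zeta|\le s)\le Cs\int_0^{1/s}e^{-at^\alpha}dt\le Cs^{5\alpha}.
\end{equation}

We also need a bound at scales below $|\zeta|$. For $x,y\in\C$, the set of $c\in[s,2s]$ with $|\phi_z(c,x)-y|\le r$ has length at most $C\sqrt{rs}$. Indeed, let $B$ be as in the proof of Lemma \ref{lem:fourier}. If $|x|\ge2Bs$, the length is at most $\min(s,2Br)$. Otherwise $|zc+x|\le Cs$, and $(zc+x)(\phi-y)$ is a quadratic in $c$ with leading coefficient $z^2-1$, which has modulus at most $Crs$ on the set in question.

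Sum this bound over $s=2^j\sqrt r$, $j\ge0$. For $c\le\sqrt r$ use \eqref{unif}, whose constants are uniform in $\alpha\le1/100$ by Lemma \ref{lem:edge}. For $r\le1/2$ we get
$$\int\min(1,|\phi|)\,\1\{|\phi-y|\le r\}\,\Pi(dc)\le Cr^{1/4-\alpha/2}+Cr^{(1-\alpha)/2}\log\frac2r\le Cr^{1/5}.$$
If $|h+\zeta|\le r|\zeta|$, then $|h|\ge|\zeta|/2$, and so $\sum_i\min(1,2|\phi_i|/|\zeta|)\ge1$. The function $\phi$ is homogeneous of degree one in $(c,x)$. The Mecke formula and scaling therefore give
\begin{equation}\label{fine}
\PP(|h+\zeta|\le r|\zeta|)\le C|\zeta|^{-\alpha}r^{1/5},\qquad r\le1/2 .
\end{equation}
When $|\zeta|\le1$ and $r\le1/2$, take the geometric mean of \eqref{coarse} and \eqref{fine}. In the other cases one of the two suffices. This yields
$$\PP(|h+\zeta|\le r|\zeta|)\le C\min(1,|\zeta|^{2\alpha})\times\begin{cases}r^{1/10},&r\le1/2,\\ r^{2\alpha},&r>1/2.\end{cases}$$
Integrate against $\gamma r^{-\gamma-1}dr$, using $2\alpha\le1/50<\gamma<1/10$.
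\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:bulk}(i).}
Let $F=\E(\Im h/|h|)^\gamma\le1$. Use $(\Im h)^\gamma\le\sum_i(\Im\phi_i)^\gamma$, then the Mecke formula, Lemma \ref{lem:frac} and \eqref{im}. With $x$ distributed as $h$, this gives
$$F\le C\,\E\big[(\Im x)^\gamma I_1(x)\big]+C\eta^\gamma\,\E I_2(x),$$
where
$$I_1(x)=\int|w|^{2\gamma}|\phi|^{\alpha-\gamma}\,d\Pi,\qquad
I_2(x)=\int(1+|w|^2)^\gamma\,\Big|\frac c\phi\Big|^\gamma\min(1,|\phi|^{2\alpha})\,d\Pi .$$
For $I_1$ we used $\min(1,|\phi|^{2\alpha})\le|\phi|^\alpha$. Substituting $c=|x|s$ and writing $\hat x=x/|x|$, we find
$$I_1(x)=\alpha|x|^{-\gamma}\int_0^\infty\frac{s^{\gamma-1}\,ds}{|zs+\hat x|^{\gamma+\alpha}\,|z\hat x+(z^2-1)s|^{\gamma-\alpha}}\le C\alpha|x|^{-\gamma}.$$
Indeed, the integrand is $O(s^{\gamma-1})$ at $0$ and $O(s^{-\gamma-1})$ at infinity, and the exponents of its other two singularities add up to $2\gamma<1$.

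The integrand of $I_2$ is at most $\min(1,c^{2\alpha})$ times $(1+|w|^2)^\gamma(1+|c/\phi|^\gamma)$. By \eqref{phi}, the latter factor is bounded unless $c\asymp|x|$. There its singularities have total exponent at most $3\gamma<1$. So its average over any interval $[s,2s]$ is bounded uniformly in $x$ and $s$. Summing over dyadic intervals gives $I_2(x)\le C_\alpha$.

Thus $F\le C\alpha F+C_\alpha\eta^\gamma$. If $C\alpha\le1/2$, then $F\le2C_\alpha\eta^\gamma$, and so
$$\PP(\Im h>s^2\eta)\le\PP(|h|>s)+2C_\alpha s^{-\gamma}.$$
By tightness, the right side tends to $0$ as $s\to\infty$, uniformly in $\eta$. Hence $D(E)<\infty$ almost surely. Proposition \ref{prop:type}(ii) and Theorem \ref{thm:lsd} complete the proof. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{thm:bulk}(ii).}
Put $\eps=1-\alpha$ and normalize $k(c)=\eps c^{-\alpha}$, so that $\int_0^sc\,\Pi(dc)=s^\eps$. Suppose that $E\in[\delta,1-\delta]$ is real. We first show that $h-E\to0$ in probability as $\eps\to0$, uniformly in $E$.

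By Lemma \ref{lem:fourier}, the density of $h$ is at most $C\eps^{-1/\alpha}$. So $\PP(|h|\le\eps^2)\to0$. Divide the children of the root into three classes.
\begin{itemize}
\item Those with $|h_i|\le\eps^2$. Lemma \ref{lem:edge} gives $\int\min(1,|\phi|)\,d\Pi\le C$ uniformly in $\eps$, since $\eps u^\eps\log(2+1/u)\le C$ for $u\le1$. So this class contributes $o(1)$ to $\E\sum_i\min(1,|\phi_i|)$.
\item Those with $|h_i|>\eps^2$ and $c_i>\eps^3$. By the same lemma, they contribute $O(\eps\log(1/\eps))$ to that expectation.
\item The others. They have $\phi_i=c_i(E+O(\eps))$. The sum of their conductances has mean $(1-o(1))\eps^{3\eps}\to1$ and variance at most $\eps^3$.
\end{itemize}
This proves the claim.

Let $J=[E-\delta/2,E+\delta/2]$. If $x\in J$, $|Y-E|\le\delta/4$ and $c\le\eps$, then for small $\eps$ we have $Y+\phi\in J$ and $w\ge c/(1-\delta/2+\eps)$. Since $\eps^\eps\to1$, for $\eps$ small and then $K$ large,
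$$\int w(c,x)\,\1\{Y+\phi(c,x)\in J\}\,M_K(dg_{c,Y})\ge1+\delta/4\qquad\text{for all }x\in J .$$
Iterate this bound, use \eqref{g}, and integrate over the directions with $x\in J$. We get $\int\Xi\,dM_K^n\ge a(1+\delta/4)^n$, which contradicts \eqref{res1}. So $[\delta,1-\delta]$ contains no real energy, and Proposition \ref{prop:type}(i) applies. The endpoints carry no mass, by Theorem \ref{thm:lsd}. \qed

\subsection{Proof of Corollary \ref{cor}}

Let $\mu_n$ be the spectral measure of $\cS_n$ at vertex $1$. By exchangeability,
$$\E Q_n(I,\eps)=\E\,(\mu_n\otimes\mu_n)\{(s,t)\in I^2:|s-t|\le\eps\}.$$
The measures $\E(\mu_n\otimes\mu_n)$ converge weakly to $\E(\mu\otimes\mu)$. Apply the portmanteau theorem to the closed set above and to its interior. Almost surely $\mu$ does not charge the endpoints of $I$. So as $\eps\to0$, both $\limsup_n\E Q_n(I,\eps)$ and $\liminf_n\E Q_n(I,\eps)$ converge to
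$$\E\sum_{E\in I}\mu(\{E\})^2 .$$
This vanishes when $\mu$ is absolutely continuous on $I$. It is positive when $\mu$ is pure point on $I$, because $\E\mu(I)>0$. Finally, the terms with $j=l$ show that $\frac1n\sum_{E_j\in I}\|\psi_j\|_4^4\le Q_n(I,\eps)$. \qed

\begin{thebibliography}{AW13}

\bibitem[AAT73]{AAT} R. Abou-Chacra, P. W. Anderson and D. J. Thouless. A selfconsistent theory of localization. \emph{J. Phys. C} 6 (1973), 1734--1752.

\bibitem[AB23]{AB} A. Arras and C. Bordenave. Existence of absolutely continuous spectrum for Galton--Watson random trees. \emph{Comm. Math. Phys.} 403 (2023). arXiv:2105.10177.

\bibitem[ABL22]{ABL} A. Aggarwal, C. Bordenave and P. Lopatto. Mobility edge for L\'evy matrices. arXiv:2210.09458.

\bibitem[AL25]{AL} A. Aggarwal and P. Lopatto. Mobility edge for the Anderson model on the Bethe lattice. arXiv:2503.08949.

\bibitem[AM93]{AM} M. Aizenman and S. Molchanov. Localization at large disorder and at extreme energies: an elementary derivation. \emph{Comm. Math. Phys.} 157 (1993), 245--278.

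\bibitem[AW11]{AW11} M. Aizenman and S. Warzel. Absence of mobility edge for the Anderson random potential on tree graphs at weak disorder. arXiv:1109.2210.

\bibitem[AW13]{AW13} M. Aizenman and S. Warzel. Resonant delocalization for random Schr\"odinger operators on tree graphs. \emph{J. Eur. Math. Soc.} 15 (2013), 1167--1222.

\bibitem[BCC11]{BCC} C. Bordenave, P. Caputo and D. Chafa\"i. Spectrum of large random reversible Markov chains: heavy-tailed weights on the complete graph. \emph{Ann. Probab.} 39 (2011), 1544--1590.

\bibitem[BCS26]{BCS} E. Bordiga, G. Cipolloni and M. Salvi. Sharp threshold for the emergence of absolutely continuous spectrum in Galton--Watson trees. arXiv:2612.26946.

\bibitem[BO26]{BO} S. Becker and I. Oltman. Quantum percolation conjecture on regular trees. arXiv:2609.38017.

\bibitem[CJ17]{CJ} A. Collevecchio and P. Jung. On the speed and spectrum of mean-field random walks among random conductances. arXiv:1702.04087.

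\bibitem[DS25]{DS} R. Drogin and C. K. Smart. The regular tree Anderson model at low disorder. arXiv:2511.10564.

\bibitem[Kle98]{Kl} A. Klein. Extended states in the Anderson model on the Bethe lattice. \emph{Adv. Math.} 133 (1998), 163--184.

\bibitem[LP17]{LP} G. Last and M. Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2017.

\bibitem[MKS18]{MKS} R. G. Margiotta, R. K\"uhn and P. Sollich. Spectral properties of the trap model on sparse networks. arXiv:1802.10144.

\bibitem[Pet95]{Pe} V. V. Petrov. \emph{Limit Theorems of Probability Theory}. Oxford University Press, 1995.

\bibitem[SW86]{SW} B. Simon and T. Wolff. Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians. \emph{Comm. Pure Appl. Math.} 39 (1986), 75--90.

\end{thebibliography}

\end{document}
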